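\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsfonts,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\newcommand{\E}{\mathbf{E}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\adj}{\mathrm{adj}\,}
\newcommand{\bpsi}{\boldsymbol{\psi}}
\newcommand{\bchi}{\boldsymbol{\chi}}

\begin{document}

\title{Real eigenvalues of non-Hermitian random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A real Ginibre matrix of size $N$ has about $\sqrt{2N/\pi}$ real eigenvalues, spread uniformly over $[-1,1]$. We find the bulk density of real eigenvalues of $N\times N$ real Gaussian block band matrices with bandwidth $W\to\infty$, with no restriction on $N$. For $W\gg\sqrt N$ it is the Ginibre density. For $W\ll\sqrt N$ it has order $N/W$ and follows the arcsine law. At the threshold $W\sim\sqrt N$ it is given by Brownian motion on the hyperbolic plane, and we also obtain the limiting law of the eigenvectors and of the condition number. The proof carries the transfer operator method of M. and T. Shcherbina from characteristic polynomials over to a Kac--Rice formula.
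\end{abstract}

\section{Introduction}\label{s:1}

Let $N=nW$, and let $H=(H_{jk})_{j,k=1}^n$ be an $N\times N$ matrix made of $W\times W$ blocks. Its entries are independent real Gaussian variables with
\begin{equation}\label{ban}
\E\{(H_{jk})_{ab}\}=0,\qquad \E\{(H_{jk})_{ab}^2\}=J_{jk}/W,
\end{equation}
where
\begin{equation}\label{J}
J=1+\alpha\Delta,\qquad 0<\alpha<1/2,
\end{equation}
and $\Delta$ is the Neumann Laplacian on $\{1,\dots,n\}$. Thus $H$ is block tridiagonal, $J_{j,j\pm1}=\alpha$, and the rows of $J$ sum to one. It is convenient to measure the bandwidth by
\[
\sigma=\sqrt{2\alpha}\,W,
\]
the standard deviation of the variance profile counted between the centres of blocks. We study the density $\rho$ of real eigenvalues,
\begin{equation}\label{rho}
\E\Big\{\sum_{\lambda\in\mathrm{spec}H\cap\R}f(\lambda)\Big\}=\int f(x)\rho(x)\,dx .
\end{equation}

For Hermitian random band matrices (RBM), Fyodorov and Mirlin \cite{FM:91} predicted a localization transition at $W\sim\sqrt N$. Its delocalized side was established in \cite{YY,ER}, its localized side in \cite{Dr,FZ}, and the critical regime in \cite{GR}.

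For non-Hermitian RBM the circular law is known in great generality, see \cite{H:26a,HS}. M. and T. Shcherbina \cite{SS:25} found a transition at $W\sim\sqrt N$ for the characteristic polynomials of complex RBM, and in \cite{SS:26} they computed the crossover at the threshold. For periodic Gaussian block band matrices, Han \cite{H:26b} recently proved the transition between the planar Poisson and Ginibre processes, including a critical limit.

Real matrices have a feature that these results do not describe: part of the spectrum lies exactly on the real axis. For $n=1$, when $H$ is a real Ginibre matrix, Edelman, Kostlan and Shub computed $\rho$ exactly. Their formula gives

\begin{theorem}[\cite{EKS}]\label{t:EKS}
If $n=1$, then $\rho(x)=\sqrt{N/2\pi}\,(1+o(1))$ as $N\to\infty$, uniformly on compact subsets of $(-1,1)$.
\end{theorem}

The correlation functions of this ensemble were found in \cite{FN,BS}, and the count $\sqrt{2N/\pi}$ was extended in \cite{TV} to iid entries with four Gaussian moments. Products of real Ginibre matrices are also exactly solvable. There the number of real eigenvalues has a crossover when the number of factors is comparable to the size \cite{Si,AB}. For spatially extended systems, Xiao, Kawabata, Luo, Ohtsuki and Shindou \cite{XKLOS} observed numerically that this number grows like $\sqrt N$ in the ergodic phase and like $N$ in the localized phase, and proposed it as a test of localization. To our knowledge, its asymptotics for RBM with growing bandwidth were not known at or below the threshold.

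Our purpose is to determine $\rho$ in all regimes. Let $B,B'$ be independent standard Brownian motions, and put
\begin{equation}\label{E(T)}
\mathcal E(T)=\E\Big|\int_0^Te^{B_t-t/2}\,dB'_t\Big|,\qquad u_*=(1-x^2)^{1/2},\qquad T=\frac{N}{(\sigma u_*)^2}.
\end{equation}
The integral in (\ref{E(T)}) is the horizontal coordinate of Brownian motion on the hyperbolic half-plane. We will see that $\mathcal E(T)=(e^{T\mathbb A}|z|)(0)$, where
\begin{equation}\label{bbA}
\mathbb A=\frac12(1+z^2)\frac{d^2}{dz^2},\qquad z\in\R .
\end{equation}

\begin{theorem}\label{t:main}
Fix $\alpha\in(0,1/2)$ and $x_0<1$. As $W\to\infty$, uniformly in $n\ge1$ and $|x|\le x_0$,
\begin{equation}\label{main}
\rho(x)=\frac{\sigma u_*}{2}\,\mathcal E(T)\,(1+o(1)).
\end{equation}
In particular,
\begin{equation}\label{main2}
\rho(x)=(1+o(1))\cdot\begin{cases}\sqrt{N/2\pi},& W\gg\sqrt N,\\[4pt]
\dfrac{N}{2\sigma}\cdot\dfrac{1}{\pi\sqrt{1-x^2}},& 1\ll W\ll\sqrt N.\end{cases}
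\end{equation}
\end{theorem}

No logarithmic separation from the threshold is needed in (\ref{main2}), and $N$ may grow arbitrarily fast with $W$. The theorem concerns the bulk. We do not treat the edges $x=\pm1$, so for the total number of real eigenvalues it gives only the lower bounds $(1+o(1))\sqrt{2N/\pi}$ and $(1+o(1))N/2\sigma$.

The proof also describes the eigenvectors. Let $v=(v_j)$ and $v'=(v_j')$, with $v_j,v_j'\in\R^W$, be the unit right and left eigenvectors of a real eigenvalue. Their mass profiles and the squared condition number are
\[
\mathfrak m=\sum_j|v_j|^2\delta_{j/n},\qquad \mathfrak m'=\sum_j|v'_j|^2\delta_{j/n},\qquad \mathcal O=(v,v')^{-2}.
\]
Let $\E_x$ be the expectation given that the eigenvalue equals $x$. That is, inserting $g(v,v')$ in the sum in (\ref{rho}) multiplies $\rho(x)$ by $\E_x\{g\}$. For $T_*\ge0$ and independent standard Brownian motions $B^1,B^2,B^3$, set
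\begin{equation}\label{beta}
\begin{gathered}
\beta_t=\sqrt{T_*/2}\,B^1_t-T_*t/4,\qquad \beta'_t=\sqrt{T_*/2}\,B^2_t-T_*t/4,\\
\mathsf A=\int_0^1e^{2\beta_t}dt,\qquad \mathsf A'=\int_0^1e^{2\beta'_t}dt,\qquad \mathsf Z=\int_0^1e^{\beta_t+\beta'_t}dB^3_t .
\end{gathered}
\end{equation}

\begin{theorem}\label{t:vec}
Let $|x|<1$, $n,W\to\infty$ and $T\to T_*\in[0,\infty)$. Then for every bounded continuous $g$
\[
\E_x\Big\{g\Big(\mathfrak m,\mathfrak m',\frac{\mathcal O}{Nu_*^2}\Big)\Big\}\to
\frac{1}{\E|\mathsf Z|}\,\E\Big\{|\mathsf Z|\;g\Big(\frac{e^{2\beta_t}dt}{\mathsf A},\frac{e^{2\beta'_t}dt}{\mathsf A'},\frac{\mathsf A\mathsf A'}{\mathsf Z^2}\Big)\Big\}.
\]
\end{theorem}

For $T_*=0$ the last variable has distribution function $e^{-1/2t}$, which is the law found by Fyodorov \cite{F:18} for the real Ginibre ensemble.

The method comes from \cite{SS:25,SS:26}. There a supersymmetric representation turns an average of determinants into a power of a transfer operator. The massive modes of this operator freeze, and a diffusion on the saddle manifold remains, with the Legendre operator as its generator. In our problem the saddle manifold is not compact, and (\ref{bbA}) takes the place of the Legendre operator. The first obstacle is that the usual Kac--Rice formula for $\rho$ contains $|\det|$, which has no Grassmann representation. We fix both the left and the right eigenvector, so that the Jacobian becomes a square. The second obstacle is that the leading eigenvalue of the transfer operator is needed to order $1/W$, and exactly if $n$ is unrestricted. We obtain it from an a priori bound and a reflection symmetry.

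Eigenvector changes of variables of Kac--Rice type were used earlier in \cite{EKS,F:18,F:25}. The contour integral in the proof of Proposition \ref{p:IR} is a simple case of superbosonization \cite{LSZ}. The passage from a perturbed eigenvalue to a central limit theorem is Nagaev's method \cite{Na}.

Section \ref{s:2} constructs the transfer operator and analyses its spectrum. Theorems \ref{t:main} and \ref{t:vec} are proved in Section \ref{s:3}.

Constants $C,c>0$ may change from line to line and do not depend on $n$, $W$ or $x\in[-x_0,x_0]$. Uniformity can be checked along sequences, so we assume that $x$ converges as $W\to\infty$, and evaluate limiting objects at the limit of $x$.

\section{Transfer operator representation and spectral analysis}\label{s:2}

\subsection{A Kac--Rice formula with two vectors}

Let $p$ be the density of $H$ on the space of real block tridiagonal matrices. On the hypersurface $\det A=0$ in this space consider the measure $\omega=\delta(\det A)\,dA$. Where the cofactor of some entry is nonzero, $\omega$ is the Lebesgue measure of the other entries divided by the modulus of that cofactor.

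The block tridiagonal pattern is fully indecomposable. By a theorem of Frobenius (see \cite[Chapter 9]{BR}), $\det A$ is then an irreducible polynomial, and no cofactor vanishes identically. So all cofactors are nonzero outside a subset of the hypersurface of lower dimension, which we discard. A remaining matrix $A$ has unit null vectors, $Av=0$ and $A^Tv'=0$, without zero coordinates. Moreover,
\[
\adj A=\pm\mathcal D(A)\,v\,v'^{\,T},
\]
where $\mathcal D(A)$ is the product of the nonzero singular values. We choose the signs of $v$ and $v'$ independently at random, and define a positive measure by
\begin{equation}\label{M}
\M\{F\}=\int F(v,v')\,\mathcal D(A)\,p(A+x)\,\omega(dA).
\end{equation}
The eigenvalues of $H$ are almost surely simple, and the map $(A,x)\mapsto A+x$ has Jacobian $|\Tr\adj A|=\mathcal D(A)|(v,v')|$. Hence the area formula gives
\begin{equation}\label{KR}
\rho(x)=\M\{|(v,v')|\},\qquad \E_x\{g\}=\M\{|(v,v')|\,g\}/\rho(x).
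\end{equation}
These are the versions of $\rho$ and $\E_x$ meant in the theorems.

Let $\Pi_v$ be the orthogonal projection on $v^\perp$, and consider the $2N-1$ equations $Av=0$, $\Pi_vA^Tv'=0$. At a solution, variations of $v$ and $v'$ move $2N-2$ of the components with Jacobian $\mathcal D(A)^2$. To first order they do not move the last component $(v',Av)$, whose differential in $A$ is $\pm d(\det A)/\mathcal D(A)$. Therefore
\begin{equation}\label{M2}
\M\{F\}=\frac14\int dv\,dv'\,F(v,v')\,\E\big\{\mathcal D(A)^2\,\delta(Av)\,\delta(\Pi_vA^Tv')\big\},\qquad A=H-x,
\end{equation}
where $v$ and $v'$ run over the unit sphere.

\begin{lemma}\label{l:apriori}
For fixed $W$ and $x$, the quantity $\M\{|v_1||v_1'|\}$ is bounded away from $0$ and $\infty$ uniformly in $n$.
\end{lemma}

\textit{Proof.} Let $v(1),v'(1)$ be the first coordinates. The measure $\M$ is invariant under simultaneous rotations of $v_1$ and $v_1'$. So $\M\{|v_1||v_1'|\}$ and $\M\{|v(1)v'(1)|\}$ agree up to a factor bounded above and below in terms of $W$. Since $\mathcal D(A)|v(1)v'(1)|$ is the modulus of the cofactor of the first entry,
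\[
\M\{|v(1)v'(1)|\}=\E\{\varphi(x+(\mathbf r,\tilde G\mathbf c))\}.
\]
Here $\varphi$ is the density of the first entry of $H$, the vectors $\mathbf r,\mathbf c$ are the rest of the first row and column, and $\tilde G$ is the resolvent at $x$ of the remaining minor. This gives the upper bound.

The vectors $\mathbf r,\mathbf c$ are supported in the first two blocks. For $a,b$ in these blocks, $1/\tilde G_{ab}$ is the Gaussian entry of $H$ at position $(b,a)$ plus an independent variable. Hence $(\mathbf r,\tilde G\mathbf c)$ is tight uniformly in $n$, which gives the lower bound. $\square$

\subsection{Integral representation}

For sites $j=1,\dots,n$ and bonds $k=1,\dots,n-1$ put
\begin{gather*}
a_j=|v_j|,\quad a'_j=|v_j'|,\quad X_j=\log(a_ja_j'),\quad \gamma_j=(v_j,v_j')/(a_ja_j'),\\
s_k=\log(a_{k+1}/a_k),\quad s_k'=\log(a'_{k+1}/a'_k),\quad \xi_k=s_k+s_k'=X_{k+1}-X_k,
\end{gather*}
so that
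\begin{equation}\label{vv}
(v,v')=\sum_{j=1}^ne^{X_j}\gamma_j .
\end{equation}
To each bond we also attach variables $w_k\in\R$, $\vartheta_k\in(-\pi,\pi]$ and four Grassmann variables $\chi_k^r,\psi_k^r$, $r=1,2$. The Berezin integral is normalized by $\int\chi^1\psi^1\chi^2\psi^2=1$. All bond variables with index $0$ or $n$ are set to zero. A prime on $y_j,\mu_j,\Sigma_j$ below means that $s$ is replaced by $s'$.

The commuting part of the weight is built from
\begin{gather}
y_j=\sum_kJ_{jk}a_k^2/a_j^2=1+\alpha(e^{2s_j}-1)+\alpha(e^{-2s_{j-1}}-1),\notag\\
h_{k,k+1}=w_ke^{(s_k'-s_k)/2},\qquad h_{k+1,k}=w_ke^{(s_k-s_k')/2},\label{h}\\
h_{jj}=x\gamma_j-w_je^{\xi_j/2}-w_{j-1}e^{-\xi_{j-1}/2},\notag
\end{gather}
and the action
\begin{align}\label{S}
S_j={}&\log\frac{y_jy_j'}{1-\gamma_j^2}+x^2(1-\gamma_j^2)\Big(\frac1{y_j}+\frac1{y_j'}\Big)
+\sum_{k:|k-j|\le1}\frac{h_{jk}^2+h_{kj}^2}{2J_{jk}}\\
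&-2x^2-2\alpha u_*^2(\xi_j-\xi_{j-1}).\notag
\end{align}
For the Grassmann part set
\begin{gather}
\nu_j=\alpha\begin{pmatrix}e^{-3s_{j-1}/2}\\-e^{3s_j/2}\end{pmatrix},\quad
\mu_j=\frac{(1-\gamma_j^2)^{1/2}}{y_j}\nu_j,\quad
\Sigma_j=\alpha\begin{pmatrix}e^{-s_{j-1}}&0\\0&e^{s_j}\end{pmatrix}-\frac{\nu_j\nu_j^T}{y_j},\label{mu}\\
\bpsi_j^1=(e^{i\vartheta_{j-1}}\psi^1_{j-1},\psi^1_j),\qquad \bpsi_j^2=(\psi^2_{j-1},\psi^2_j),\notag\\
\bchi_j^1=(e^{-i\vartheta_{j-1}}\chi^1_{j-1},\chi^1_j),\qquad \bchi_j^2=(\chi^2_{j-1},\chi^2_j),\notag\\
\Psi_j=(\bpsi_j^1,\Sigma_j\bpsi_j^2),\quad \Psi_j'=(\bchi_j^2,\Sigma'_j\bchi_j^1),\quad
\eta_j^r=x(\mu_j,\bpsi_j^r),\quad \zeta_j^r=x(\mu_j',\bchi_j^r),\label{Psi}\\
q_j=1+\alpha(e^{i\vartheta_j}-1)+\alpha(e^{-i\vartheta_{j-1}}-1),\qquad \hat q_j=q_j+\Psi_j'/W.\notag
\end{gather}
Let $\mathsf E$ be the average over an integer $l$ such that $W-2-l$ is a Poisson variable with mean $Wx^2$, conditioned on $l\ge0$. Define
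\begin{align}
G_j={}&\exp\Big\{-iW\alpha u_*^2(\vartheta_j-\vartheta_{j-1})-w_j\sum_r\chi_j^r\psi_j^r+\Psi_j\Big\}\label{G}\\
&\times\mathsf E\Big\{\hat q_j^{\,l}\Big[\Big(\frac{l+1}W+\eta_j^1\eta_j^2\Big)(\hat q_j+\zeta_j^2\zeta_j^1)+x\gamma_j(x\gamma_j+\eta_j^1\zeta_j^1+\eta_j^2\zeta_j^2)\Big]\Big\},\notag\\
K_j={}&\frac{(y_jy_j')^{1/2}}{J_{jj}^{1/2}(1-\gamma_j^2)^{3/2}}\;e^{-WS_j/2}\,G_j .\label{K}
\end{align}
Thus $K_j$ depends only on $\gamma_j$ and the variables of the bonds $j-1$ and $j$.

\begin{proposition}\label{p:IR}
Let $W\ge3$. There are $C_W,\kappa_W>0$, depending on $W,x,\alpha$ but not on $n\ge1$, such that for functions $F$ of $(s,s',\gamma)$
\begin{equation}\label{IR}
\M\{e^{(X_1+X_n)/2}F\}=C_W\kappa_W^n\int F\prod_{j=1}^nK_j\;d\gamma\,ds\,ds'\,dw\,d\vartheta\,d\chi\,d\psi .
\end{equation}
\end{proposition}

\textit{Proof.} We evaluate (\ref{M2}), dropping factors of the form $C_W\kappa_W^n$. The measure $dv\,dv'$ becomes
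\begin{equation}\label{dv}
\prod_j(a_ja_j')^W(1-\gamma_j^2)^{(W-3)/2}\,d\gamma\,ds\,ds'.
\end{equation}

\textit{Step 1. The constraints.} In block $j$ we take for the rows an orthonormal basis beginning with $v_j'/a_j',\,e_j$, and for the columns one beginning with $v_j/a_j,\,e_j'$. Here $e_j,e_j'$ lie in the plane of $v_j,v_j'$, with $(e_j,v_j)>0$ and $(e_j',v_j')>0$, so that $(e_j,e_j')=-\gamma_j$. Both bases are completed by the same $W-2$ vectors.

The matrix $H$ splits into four independent parts: the corner entries $h_{jk}$ of the blocks, the rest of their first columns, the rest of their first rows, and the remainder $H^\perp$. The delta functions in (\ref{M2}) constrain the first three parts separately and do not involve $H^\perp$.

Let $Y_{jk}$ be the projection of $H_{jk}v_k$ on $(v_j')^\perp$. The constraint on the first columns is
\begin{equation}\label{Y}
\sum_kY_{jk}=xa_j(1-\gamma_j^2)^{1/2}e_j .
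\end{equation}
The left side has $W-1$ independent coordinates of variance $a_j^2y_j/W$. So (\ref{Y}) contributes the factor
\[
(a_j^2y_j)^{-(W-1)/2}\exp\{-Wx^2(1-\gamma_j^2)/2y_j\}.
\]
The first rows give the same factor with primes.

The constraint on the corners says that the tridiagonal matrix
\[
\tilde h_{jk}=a_j'(h_{jk}-x\gamma_j\mathbf 1_{j=k})a_k
\]
has zero row and column sums. Its solutions are $\tilde h_{k,k+1}=\tilde h_{k+1,k}=g_kw_k$, where $g_k=(a_ka_{k+1}a_k'a_{k+1}')^{1/2}$. This is (\ref{h}).

Put $a=(a_j)$, a unit vector. The delta function on $a^\perp\subset\R^n$ is $a_n$ times the delta function of the first $n-1$ coordinates. So passing from $h$ to $\tilde h$ produces the factor
\[
\prod_ja_ja_j'\Big/\prod_{|j-k|\le1}a_j'a_k=\prod_kg_k^{-2}.
\]
The remaining linear change to the variables $\tilde h_{k,k+1}$ and the $2n-1$ constraints is unimodular. Thus the corners give $\prod_kdw_k/g_k$ times their Gaussian density $\prod_jJ_{jj}^{-1/2}\prod_{j,k}e^{-Wh_{jk}^2/2J_{jk}}$.

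The terms $\xi_j-\xi_{j-1}$ in (\ref{S}) sum to zero. Combining the above factors with (\ref{dv}), we obtain $\Gamma^{-1}\prod_j(K_j/G_j)$, where $K_j/G_j$ denotes the scalar prefactor in (\ref{K}) and
\[
\Gamma=\prod_kg_k\Big/\prod_ja_ja_j'=e^{-(X_1+X_n)/2}.
\]

\textit{Step 2. Removing the null vectors.} Replace the basis vector $v_k/a_k$ by
\[
(a_ka_{k+1})^{-1/2}(v_1,\dots,v_k,0,\dots,0)\quad\text{if }k<n,
\]
and by $v$ if $k=n$. Do the same for the rows. One row and one column of $A$ now vanish. Deleting them leaves a matrix $\hat A$ with $\mathcal D(A)=\Gamma|\det\hat A|$, and
\[
\hat A=\begin{pmatrix}-\mathrm{diag}\{w_k\}&\hat Y'^{\,T}\\ \hat Y&H^\perp-x\bigoplus_j\mathrm{diag}\{-\gamma_j,1,\dots,1\}\end{pmatrix}.
\]
In block $j$, the matrix $\hat Y$ has only the columns $j-1$ and $j$. They are
\[
Y_{j,j-1}/(a_{j-1}a_j)^{1/2}\quad\text{and}\quad -Y_{j,j+1}/(a_ja_{j+1})^{1/2}.
\]
Given (\ref{Y}), the rows of this pair of columns are independent Gaussian vectors with covariance $\Sigma_j/W$. The row $e_j$ has mean $x\mu_j$, and the others are centred. The same holds for $\hat Y'$ with primes. Since $\Gamma^{-1}\Gamma^2=\Gamma$, it remains to show that the conditional expectation of $(\det\hat A)^2$ equals $\int\prod_jG_j\,d\vartheta\,d\chi\,d\psi$.

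\textit{Step 3. The square of the determinant.} Write $(\det\hat A)^2$ as the Berezin integral of $\exp\sum_r(\chi^r,\hat A\psi^r)$. The first $n-1$ components of $\chi^r,\psi^r$ are the bond variables. For the other indices $b$ set $p_b=\chi_b^2\chi_b^1$ and $\bar p_b=\psi_b^1\psi_b^2$, and let $P_j,\bar P_j$ be their sums over block $j$. For the moment we omit the phases in $\bpsi_j^1,\bchi_j^1$. Averaging over the centred Gaussian entries gives
\[
\mathcal F(P,\bar P)=\exp\Big\{\frac1W\sum_{j,k}J_{jk}P_j\bar P_k+\frac1W\sum_j(P_j\Psi_j+\bar P_j\Psi_j')\Big\}.
\]
Let $\partial_j,\bar\partial_j$ be the derivatives in $P_j,\bar P_j$. Since $p_b^2=\bar p_b^2=0$,
\[
\mathcal F=\prod_j\prod_{b\text{ in block }j}(1+p_b\partial_j)(1+\bar p_b\bar\partial_j)\,\mathcal F\Big|_{P=\bar P=0}.
\]
Now integrate over the variables of one index $b$, including the terms that come from the mean of $\hat A$. Each of the $W-2$ common basis vectors gives the operator $x^2+\partial_j\bar\partial_j$. For the pair $e_j,e_j'$ the mean terms are $\sum_r(x\gamma_j\chi_b^r\psi_b^r+\chi_b^r\eta_j^r+\zeta_j^r\psi_b^r)$, and they give
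\[
(\partial_j+\eta_j^1\eta_j^2)(\bar\partial_j+\zeta_j^2\zeta_j^1)+x\gamma_j(x\gamma_j+\eta_j^1\zeta_j^1+\eta_j^2\zeta_j^2).
\]
Expand $(x^2+\partial_j\bar\partial_j)^{W-2}$ in powers $(\partial_j\bar\partial_j)^l$ and put $P_j=WZ_j$. Then $\bar\partial_j$ acts as multiplication by $(JZ)_j+\Psi_j'/W$. By the Cauchy formula, $\partial_j^{\,l}$ can be replaced by $l!\,(WZ_j)^{-l}$ followed by averaging over $|Z_j|=1$. The coefficients that arise are
\[
\binom{W-2}{l}x^{2(W-2-l)}\frac{l!}{W^l}=\frac{(W-2)!}{W^{W-2}}\cdot\frac{(Wx^2)^{W-2-l}}{(W-2-l)!},
\]
which are proportional to the weights of $\mathsf E$.

Finally, substitute $\psi_k^1\to\psi_k^1/Z_k$ and $\chi_k^1\to Z_k\chi_k^1$. The Berezinian is one, and the integrand now depends only on the ratios $Z_{k+1}/Z_k=e^{i\vartheta_k}$. We have $(JZ)_j/Z_j=q_j$, and the phases in $\bpsi_j^1,\bchi_j^1$ are restored. The result is $\prod_jG_j$, because the terms $\vartheta_j-\vartheta_{j-1}$ in (\ref{G}) sum to zero. $\square$

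\subsection{Analysis of the kernels $K_j$}

Let $\tilde s,\tilde s',\tilde w,\tilde\vartheta,\tilde\gamma$ be the corresponding variables multiplied by $\sqrt W$. From now on we integrate over these variables and absorb the Jacobian in $C_W\kappa_W^n$. We extend $K_j$ by zero outside their range, and write $\mathbf b_k=(\tilde s_k,\tilde s_k',\tilde w_k,\tilde\vartheta_k)$. The matrix
\[
\T_0=\alpha u_*^2\begin{pmatrix}1&0\\0&1\end{pmatrix}+(2x^2-1)\alpha^2\begin{pmatrix}1&-1\\-1&1\end{pmatrix}
\]
has eigenvalues $\alpha u_*^2$ and $\alpha((1-2\alpha)u_*^2+2\alpha x^2)$, so it is positive definite. For a bond variable $f$ we abbreviate $\T_0[f]_j=(f_{j-1},f_j)\,\T_0\,(f_{j-1},f_j)^T$.

\begin{lemma}\label{l:K}
For every $R>0$ and all large $W$, the coefficients of the Grassmann polynomial $K_j$ are bounded by
\[
C_R\exp\{-R(|\mathbf b_{j-1}|+|\mathbf b_j|+|\tilde\gamma_j|)\}.
\]
As $W\to\infty$, $K_j$ converges pointwise to
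\begin{align}\label{K*}
K_j^*=\frac{u_*^2}{J_{jj}^{1/2}}\exp\Big\{&-\T_0[\tilde s]_j-\T_0[\tilde s']_j-\tfrac12\T_0[\tilde\vartheta]_j-\tfrac12\mathcal Q_j\\
&+u_*^{-2}(\bpsi_j^1,\T_0\bpsi_j^2)+(\bchi_j^2,\T_0\bchi_j^1)\Big\},\notag
\end{align}
where $\bpsi_j^1,\bchi_j^1$ are taken without phases and
\[
\mathcal Q_j=(1-2x^2)\tilde\gamma_j^2+(x\tilde\gamma_j-\tilde w_{j-1}-\tilde w_j)^2/J_{jj}+(\tilde w_{j-1}^2+\tilde w_j^2)/\alpha .
\]
\end{lemma}

\textit{Proof.} We have $\sum_kh_{jk}a_k=x\gamma_ja_j$ and $\sum_kh_{kj}a_k'=x\gamma_ja_j'$. By the Cauchy--Schwarz inequality, the sum over $k$ in (\ref{S}) is at least $\frac12x^2\gamma_j^2(1/y_j+1/y_j')$. By (\ref{h}), it is also at least $(w_{j-1}^2+w_j^2)/\alpha$. Combine these bounds with weights $1-\varepsilon$ and $\varepsilon$, where $\varepsilon\in(0,1)$ and $(1+\varepsilon)x_0^2<1$. With $\tau=(1+\varepsilon)/2$,
\[
\log y+(1-\tau\gamma^2)/y-1\ge\log(1-\tau\gamma^2)\ge\tau\log(1-\gamma^2).
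\]
Multiplying this by $x^2$ and using it for $y_j$ and $y_j'$, we get
\[
S_j\ge u_*^2(L_j+L_j')-(1-2\tau x^2)\log(1-\gamma_j^2)+\varepsilon(w_{j-1}^2+w_j^2)/\alpha,
\]
where $L_j=\log y_j-2\alpha(s_j-s_{j-1})$. The function $L_j$ is convex in $(s_{j-1},s_j)$ and has a nondegenerate minimum $0$ at the origin. Hence
\[
L_j\ge c\sum_{k=j-1,j}\min\{s_k^2,|s_k|\}.
\]

Next, $|q_j|\le1-c(\vartheta_{j-1}^2+\vartheta_j^2)$, and $l\ge u_*^2W/2$ except with probability $e^{-cW}$. The expansion of $\hat q_j^{\,l}$ in $\Psi_j'/W$ has at most three terms, and $y_j\ge1-2\alpha$. So the coefficients of $G_j$ are bounded by
\[
C(1+w_j^2)\exp\{C(|s_{j-1}|+|s_j|+|s'_{j-1}|+|s'_j|)-cW(\vartheta_{j-1}^2+\vartheta_j^2)\}.
\]
Together with the bound on $S_j$, this proves the first assertion.

For the limit we use
\begin{equation}\label{taylor}
\log y+x^2/y-x^2=u_*^2(y-1)+(x^2-\tfrac12)(y-1)^2+O(|y-1|^3).
\end{equation}
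The linear terms in $s,s'$ cancel against the last term of (\ref{S}), and we get
\[
WS_j/2\to\T_0[\tilde s]_j+\T_0[\tilde s']_j+\mathcal Q_j/2.
\]
Up to an exponentially small error, $\mathsf E\{q_j^l\}=q_j^{W-2}\exp\{Wx^2(1/q_j-1)\}$. So (\ref{taylor}) also gives
\[
e^{-iW\alpha u_*^2(\vartheta_j-\vartheta_{j-1})}\,\mathsf E\{q_j^l\}\to e^{-\T_0[\tilde\vartheta]_j/2}.
\]
Since $|q_j|\le1$ and $l/W\to u_*^2$ in probability, the rest of $G_j$ tends to
\[
e^{\Psi_j+u_*^2\Psi_j'}(u_*^2+\eta_j^1\eta_j^2)(1+\zeta_j^2\zeta_j^1)
=u_*^2\exp\{\Psi_j+u_*^{-2}\eta_j^1\eta_j^2+u_*^2\Psi_j'+\zeta_j^2\zeta_j^1\},
\]
evaluated at $s=s'=0$, $\vartheta=0$, $\gamma_j=0$. At that point $u_*^2\Sigma_j+x^2\mu_j\mu_j^T=\T_0$, and (\ref{K*}) follows. $\square$

Let $\T$ be the $(n-1)\times(n-1)$ matrix of the form $\sum_j\T_0[f]_j$. It equals
\[
\T=2\alpha u_*^2+(2x^2-1)\alpha^2\nabla\nabla^T,
\]
where $\nabla$ is the discrete gradient and $\nabla^T\nabla=-\Delta$. For $t\in\mathbb C^3$ put $\phi_j(t)=\exp\{t_1\tilde s_j+t_2\tilde s_j'+t_3\tilde\gamma_j\}$.

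\begin{lemma}\label{l:gauss}
There are $c_*,\lambda_*>0$ such that for all $n\ge1$
\begin{equation}\label{I_n}
I_n(t):=\int\prod_{j=1}^nK_j^*\phi_j(t)=c_*\lambda_*^n\exp\Big\{\frac{t_1^2+t_2^2}4(\mathbf 1,\T^{-1}\mathbf 1)+\frac{nt_3^2}{2u_*^2}\Big\}.
\end{equation}
\end{lemma}

\textit{Proof.} We omit factors of the form $c\lambda^n$. At $t=0$, the integrals over $\tilde s,\tilde s',\tilde\vartheta$ give $(\det\T)^{-1/2}$ each, and the Berezin integral gives $(\det\T)^2$.

Integration over $\tilde w$, with the factors $J_{jj}^{-1/2}$ included, is a convolution of Gaussian densities. The resulting covariance is $\mathrm{diag}\{J_{jj}\}$ plus $\alpha/2$ times the signless Laplacian, that is, $\tilde J=1+\alpha\Delta/2$. We are left with
\[
(\det\tilde J)^{-1/2}\exp\{-\tfrac12(\tilde\gamma,(1-2x^2+x^2\tilde J^{-1})\tilde\gamma)\}.
\]
Integration over $\tilde\gamma$ gives the power $-1/2$ of
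\[
\det\big((1-2x^2)\tilde J+x^2\big)=\det\big(u_*^2+(x^2-\tfrac12)\alpha\nabla^T\nabla\big)=u_*^2\det(\T/2\alpha).
\]
So all determinants cancel. The dependence on $t$ is that of a Gaussian Laplace transform, and $\mathbf 1$ is an eigenvector of $1-2x^2+x^2\tilde J^{-1}$ with eigenvalue $u_*^2$. $\square$

\subsection{The leading eigenvalue}

Let $\mathcal H$ be the tensor product of $L_2(\R^4)$ and the Grassmann algebra of one bond. For $1<j<n$, the kernel $\int K_j\phi_j(t)\,d\tilde\gamma_j$ does not depend on $j$. It defines an operator $\K(t)$ on $\mathcal H$, which maps functions of the bond $j-1$ to functions of the bond $j$. The sites $1$ and $n$ give a vector $\mathbf f(t)$ and a functional $\mathbf f'(t)$. By (\ref{IR}), for $n\ge2$
\begin{equation}\label{op}
\M\Big\{e^{(X_1+X_n)/2}\prod_j\phi_j(t)\Big\}=C_W\kappa_W^n\,\mathbf f'(t)\,\K(t)^{n-2}\,\mathbf f(t).
\end{equation}
These objects are analytic in $|t|<1$. By Lemma \ref{l:K} and dominated convergence, they converge in norm, uniformly in $t$, to the objects $\K_*(t),\mathbf f_*(t),\mathbf f'_*(t)$ built from $K_j^*$. Convergence of the operators holds in the Hilbert--Schmidt norm. Inserting a power of $\tilde\gamma_j$ in the kernels keeps the norms bounded.

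\begin{lemma}\label{l:spec}
There is $r>0$ such that the following holds for large $W$ and $|t|\le r$. The operator $\K(t)$ has a simple eigenvalue $\lambda(t)$, analytic in $t$, whose spectral projection $\mathcal P(t)$ satisfies
\begin{equation}\label{gap}
\|\lambda(t)^{-m}\K(t)^m-\mathcal P(t)\|\le Ce^{-cm},\qquad |\mathbf f'(t)\mathcal P(t)\mathbf f(t)|\ge c .
\end{equation}
Put $\Lambda(t)=\kappa_W\lambda(t)$ and $t^0=(1,1,0)/(2\sqrt W)$. Then $\Lambda(\pm t^0)=1$, $\kappa_W\lambda_*\to1$, and
\begin{equation}\label{Lambda}
\log\Lambda(t)=\tfrac12(t,\mathcal C_Wt)-\tfrac12(t^0,\mathcal C_Wt^0)+O(|t|^4+W^{-2}),
\end{equation}
where the pairing is bilinear and
\begin{equation}\label{C}
\mathcal C_W\to u_*^{-2}\,\mathrm{diag}\{1/4\alpha,\ 1/4\alpha,\ 1\}.
\end{equation}
\end{lemma}

\textit{Proof.} The operator $\K_*(0)$ is a tensor product of six operators. Four of them act in $L_2(\R)$ and have strictly positive symmetric Hilbert--Schmidt kernels. By the Perron--Frobenius theorem, each has a simple eigenvalue that strictly dominates the rest of the spectrum in modulus. Its eigenfunction is positive, and so are the boundary vectors.

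The other two act on the Grassmann algebras of $\psi$ and of $\chi$. Up to a rescaling, the kernel of each is
\[
\exp\{d(\psi^1\psi^2+\tilde\psi^1\tilde\psi^2)+e(\psi^1\tilde\psi^2+\tilde\psi^1\psi^2)\},
\]
where $d>|e|$ are the diagonal and off-diagonal entries of $\T_0$. On the even part of the algebra the eigenvalues are $r_\pm=d\pm\sqrt{d^2-e^2}$, and on the odd part they have modulus $|e|$. So $r_+$ is simple and dominant. The boundary vectors have a nonzero overlap with it, since $\det\T=(r_+^n-r_-^n)/(r_+-r_-)$.

Thus $\K_*(0)$ has a simple dominant eigenvalue with a nonzero overlap, and by (\ref{I_n}) this eigenvalue is $\lambda_*$. Perturbation theory for an isolated eigenvalue \cite[Chapter VII]{Ka} gives (\ref{gap}). It also shows that $\lambda(t)$ and $\mathcal P(t)$ converge, uniformly in $|t|\le r$, to their analogues for $\K_*(t)$. Since $\T\mathbf 1-2\alpha u_*^2\mathbf 1$ is supported at the two ends and $\T\ge c$, we have $(\mathbf 1,\T^{-1}\mathbf 1)=n/(2\alpha u_*^2)+O(1)$. Hence (\ref{I_n}) implies (\ref{C}) for the Hessian $\mathcal C_W$ of $\log\lambda$ at $0$.

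The measure $\M$ is invariant under the reflection $j\to n+1-j$ and under $v\to-v$. The first reverses the signs of $\sum_k s_k$ and $\sum_k s_k'$, and the second reverses the sign of $\sum_j\gamma_j$. So (\ref{op}) is even in $t$ for every $n$. Letting $n\to\infty$ at fixed $W$, we find that $\lambda(t)=\lambda(-t)$.

For $t=-t^0$ the left side of (\ref{op}) is $\M\{e^{X_1}\}$. By Lemma \ref{l:apriori} it stays between two positive constants as $n\to\infty$. In view of (\ref{gap}), this forces $\Lambda(-t^0)=1$. The remaining statements follow, by Taylor's formula for the even function $\log\Lambda$. $\square$

Consider now sequences $\theta=(\theta_k)_{k=1}^n$ in $\mathbb C^3$ that are piecewise constant, have a bounded number of jumps, and satisfy $\max_k|\theta_k|=o(\sqrt W)$. Put
\begin{gather*}
F_\theta=e^{(X_1+X_n)/2}\exp\sum_k(\theta_{k1}s_k+\theta_{k2}s_k'+\theta_{k3}\gamma_k),\qquad
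\Lambda_\theta=\prod_k\Lambda(\theta_k/\sqrt W).
\end{gather*}

\begin{proposition}\label{p:est}
Uniformly in $n\ge2$ and in the positions of the jumps,
\begin{equation}\label{est1}
\M\{F_\theta\}=\tfrac12Wu_*\,\Lambda_\theta\,(1+o(1)).
\end{equation}
If $\theta_{k3}=0$ for all $k$, then also
\begin{equation}\label{est2}
|\M\{F_\theta\gamma_k\gamma_l\}|\le Ce^{-c|k-l|}|\Lambda_\theta|,\qquad |\M\{F_\theta\gamma_k^4\}|\le CW^{-1}|\Lambda_\theta| .
\end{equation}
\end{proposition}

\textit{Proof.} As in (\ref{op}), $\M\{F_\theta\}$ is a matrix element of a product of a bounded number of powers $\K(t)^m$, with $t\to0$. By (\ref{gap}) and norm convergence,
\[
\|\lambda(t)^{-m}\K(t)^m-\lambda_*^{-m}\K_*(0)^m\|\to0
\]
uniformly in $m$. Using (\ref{I_n}) and $\kappa_W\lambda_*\to1$, we obtain $\M\{F_\theta\}=c_*C_W\Lambda_\theta(1+o(1))$.

The constant $C_W$ does not depend on $n$, so we can find it at $n=1$. There (\ref{KR}), (\ref{IR}) and Lemmas \ref{l:K}, \ref{l:gauss} give
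\[
\rho(x)=c_*C_W\,\big(2/\pi Wu_*^2\big)^{1/2}(1+o(1)).
\]
Comparison with Theorem \ref{t:EKS} yields $c_*C_W=\frac12Wu_*(1+o(1))$. This proves (\ref{est1}).

Each factor $\gamma_k=\tilde\gamma_k/\sqrt W$ costs $CW^{-1/2}$. This gives (\ref{est2}) apart from the exponential factor. To obtain that factor, let $\mathcal S$ be the involution of $\mathcal H$ induced by $w\to-w$ and $\chi^r\to-\chi^r$. The kernel $K_j$ is unchanged if this substitution is made on both bonds together with $\gamma_j\to-\gamma_j$. Hence, when $t_3=0$, the vector $\mathbf f(t)$ is even, $\K(t)$ commutes with $\mathcal S$, and an insertion of $\tilde\gamma_k$ reverses the parity.

The projection $\mathcal P(t)$ has rank one, commutes with $\mathcal S$, and does not annihilate $\mathbf f(t)$. So it annihilates odd vectors. Between the sites $k$ and $l$ the operators act on an odd vector, and (\ref{gap}) gives the factor $Ce^{-c|k-l|}$. $\square$

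\section{Proof of Theorems \ref{t:main} and \ref{t:vec}}\label{s:3}

We begin with the function $\mathcal E$. By Brownian scaling, $\mathcal E(T_*)=\sqrt{T_*}\,\E|\mathsf Z|$, with $\mathsf Z$ of (\ref{beta}). The expectation $\E|\mathsf Z|$ is positive and continuous in $T_*\ge0$.

\begin{lemma}\label{l:E}
We have $\mathcal E(T)=(e^{T\mathbb A}|z|)(0)$. Moreover, $\mathcal E(T)\sim\sqrt{2T/\pi}$ as $T\to0$, and $\mathcal E(T)\sim T/\pi$ as $T\to\infty$.
\end{lemma}

\textit{Proof.} At $T_*=0$ the variable $\mathsf Z$ is standard Gaussian, which gives the behaviour at $0$. Reversing time (cf. \cite{ADY}), we see that the integral in (\ref{E(T)}) has the law of
\[
z_T=\int_0^Te^{B_T-B_t-(T-t)/2}\,dB_t'.
\]
This process solves $dz=z\,dB+dB'$ with $z_0=0$, so its generator is $\mathbb A$.

The function $f(z)=2z\arctan z-\log(1+z^2)$ has a bounded derivative and satisfies $\mathbb Af=1$. Hence $\E\{f(z_T)\}=T$. Since $0\le\pi|z|-f(z)\le C\log(2+|z|)$, Jensen's inequality gives
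\[
T\le\pi\mathcal E(T)\le T+C\log(2+\mathcal E(T)),
\]
and the claim follows. $\square$

For a set $I$ of consecutive sites write
\[
Z_I=\sum_{k\in I}e^{X_k}\gamma_k,\qquad T_I=\frac{|I|}{2\alpha u_*^2W}.
\]
By (\ref{KR}) and (\ref{vv}), $\rho(x)=\M\{|Z_I|\}$ and $T=T_I$ for $I=\{1,\dots,n\}$.

Note that $e^{X_p}=F_\theta$ for
\begin{equation}\label{pin}
\theta_k=(\tfrac12,\tfrac12,0)\quad(k<p),\qquad \theta_k=-(\tfrac12,\tfrac12,0)\quad(k\ge p).
\end{equation}
In this case $\Lambda_\theta=1$, so $\M\{e^{X_p}\}=\frac12Wu_*(1+o(1))$. We denote by $\langle\cdot\rangle_p$ the expectation for the probability measure $e^{X_p}\M/\M\{e^{X_p}\}$.

\begin{lemma}\label{l:win}
Let $I=\{p,\dots,p+m-1\}\subset\{1,\dots,n\}$. Assume that $W,m\to\infty$ and $T_I\to T_*<\infty$, with $n$ and $p$ arbitrary. Under $\langle\cdot\rangle_p$, the variable
\[
\mathsf Z_I=u_*(W/m)^{1/2}e^{-X_p}Z_I
\]
is bounded in $L_2$ and converges in law to $\mathsf Z$. The convergence is joint with the weak convergence of measures
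\begin{equation}\label{prof}
\frac1m\sum_{k\in I}\frac{a_k^2}{a_p^2}\,\delta_{(k-p)/m}\to e^{2\beta_t}dt,\qquad
\frac1m\sum_{k\in I}\frac{a_k'^{\,2}}{a_p'^{\,2}}\,\delta_{(k-p)/m}\to e^{2\beta'_t}dt .
\end{equation}
In particular,
\begin{equation}\label{win}
\M\{|Z_I|\}=\tfrac12\sigma u_*\,\mathcal E(T_I)\,(1+o(1)).
\end{equation}
\end{lemma}

\textit{Proof.} Add to (\ref{pin}) a step function supported in $I$. Let its first two components be bounded complex numbers, and its third component be $iu_*(W/m)^{1/2}$ times bounded real numbers. Apply (\ref{est1}), (\ref{Lambda}) and (\ref{C}). Since $m\le CW$, the remainders in (\ref{Lambda}) sum to $O(1/m)$.

By (\ref{C}), each site of $I$ contributes $1/(4\alpha u_*^2W)$ to the variances of $\log a_k$ and $\log a_k'$. The tilt $-t^0$ contributes $-1/(8\alpha u_*^2W)$ to their means, and each site contributes $1/(u_*^2W)$ to the variance of $\sum\gamma_k$. Therefore
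\[
\Big(\log\frac{a_{p+[tm]}}{a_p},\ \ \log\frac{a'_{p+[tm]}}{a'_p},\ \ u_*\Big(\frac Wm\Big)^{1/2}\sum_{p\le k<p+tm}\gamma_k\Big),\qquad 0\le t<1,
\]
converges to $(\beta_t,\beta_t',B^3_t)$ in the sense of finite-dimensional distributions. Joint exponential moments of the first two components converge as well, uniformly in the times.

For bounded modifications of the first two components of (\ref{pin}) on $I$, we have $|\Lambda_\theta|\le C$. So (\ref{est2}) gives
\begin{equation}\label{cov}
\big|\langle e^{X_i+X_j-2X_p}\gamma_k\gamma_l\rangle_p\big|\le CW^{-1}e^{-c|k-l|},\qquad \langle\gamma_k^4\rangle_p\le CW^{-2}
\end{equation}
for $i,j,k,l\in I$. Taking $i=k$, $j=l$ and summing, we get $\langle\mathsf Z_I^2\rangle_p\le C$.

Split $I$ into $K$ intervals whose lengths differ by at most one. Let $k_*$ be the first site of the interval that contains $k$, and put $f_k=e^{X_k-X_p}-e^{X_{k_*}-X_p}$. Expanding $f_k^4$ and using the convergence of exponential moments, we get
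\[
\max_k\langle f_k^4\rangle_p^{1/2}\le\varepsilon_K+o(1),
\]
where $\varepsilon_K\to0$ as $K\to\infty$. By (\ref{cov}) and H\"older's inequality,
\[
|\langle f_kf_l\gamma_k\gamma_l\rangle_p|\le CW^{-1}\min\{e^{-c|k-l|},\ \varepsilon_K+o(1)\}.
\]
Thus replacing $X_k$ by $X_{k_*}$ in $\mathsf Z_I$ causes an $L_2$ error that vanishes in the limit $W\to\infty$ followed by $K\to\infty$. After this replacement, $\mathsf Z_I$ converges in law to a Riemann--It\^o sum for $\mathsf Z$, and these sums converge to $\mathsf Z$ as $K\to\infty$.

The integrals of a continuous function against the measures in (\ref{prof}) are approximated in the same way. There the exponential moments give a small error in $L_1$. This proves the joint convergence. Finally, by uniform integrability,
\[
\M\{|Z_I|\}=\M\{e^{X_p}\}\,\frac{(m/W)^{1/2}}{u_*}\,\langle|\mathsf Z_I|\rangle_p=\tfrac12\sqrt{mW}\;\E|\mathsf Z|\,(1+o(1)).
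\]
This is (\ref{win}), because $\sigma u_*\sqrt{T_I}=\sqrt{mW}$. $\square$

\medskip

\textit{Proof of Theorem \ref{t:main}.} It suffices to consider sequences along which $n$ is constant or tends to infinity, and $T$ has a limit in $[0,\infty]$.

Let $n$ be constant. By Lemmas \ref{l:K} and \ref{l:gauss}, $\sqrt We^{-X_1}(v,v')$ converges under $\langle\cdot\rangle_1$, with its moments, to a centred Gaussian variable of variance $n/u_*^2$. So $\rho(x)=\sqrt{N/2\pi}\,(1+o(1))$. This is (\ref{main}), since $T\to0$.

If $n\to\infty$ and $T$ has a finite limit, then (\ref{main}) is (\ref{win}) with $I=\{1,\dots,n\}$.

It remains to treat $T\to\infty$. Fix a large $T_1$. Split $\{1,\dots,n\}$ into intervals $I_1,I_2,\dots$ with $T_1/2\le T_{I_i}\le T_1$, and split each of these into cells of length between $W/2$ and $W$. Lemma \ref{l:win} holds along arbitrary sequences, so (\ref{win}) is uniform in $i$. By Lemma \ref{l:E},
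\begin{equation}\label{sum}
\sum_i\M\{|Z_{I_i}|\}=\frac{\sigma u_*T}{2\pi}\,\big(1+\varepsilon(T_1)+o(1)\big),
\end{equation}
where $\varepsilon(T_1)$ denotes a quantity that tends to zero as $T_1\to\infty$, uniformly in the other parameters.

We show that the intervals contribute almost additively. For any real numbers $Z_i$,
\begin{equation}\label{add}
0\le\sum_i|Z_i|-\Big|\sum_iZ_i\Big|\le2\sum_{i<i'}\min\{|Z_i|,|Z_{i'}|\}.
\end{equation}
Also,
\[
\min\{|Z_{I_i}|,|Z_{I_{i'}}|\}\le\sum_{Q\subset I_i}\sum_{Q'\subset I_{i'}}|Z_QZ_{Q'}|^{1/2},
\]
where $Q,Q'$ run over cells. If $Q$ and $Q'$ start at the sites $p<p'$, then
\[
|Z_QZ_{Q'}|^{1/2}\le e^{(X_p+X_{p'})/2}\big(1+e^{-2X_p}Z_Q^2+e^{-2X_{p'}}Z_{Q'}^2\big).
\]
The prefactor on the right is $F_\theta$ with $\theta_k=(\frac12,\frac12,0)$ for $k<p$, $\theta_k=0$ for $p\le k<p'$, and $\theta_k=-(\frac12,\frac12,0)$ for $k\ge p'$. By (\ref{Lambda}), $|\Lambda(0)|\le e^{-c/W}$. Expanding a square changes $\theta$ by a bounded amount on at most $W$ sites and inserts $\gamma_k\gamma_l$. So Proposition \ref{p:est} gives
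\[
\M\{|Z_QZ_{Q'}|^{1/2}\}\le CWe^{-c(p'-p)/W},
\]
with constants that do not depend on $T_1$.

The sum of these bounds over all pairs of cells separated by a given endpoint of an interval is at most $CW$. There are at most $2T/T_1$ intervals. Hence (\ref{add}) yields
\[
\Big|\rho(x)-\sum_i\M\{|Z_{I_i}|\}\Big|\le CWT/T_1 .
\]
Combine this with (\ref{sum}), let $W\to\infty$, and then let $T_1\to\infty$. Since $\sigma u_*\ge cW$, we get
\[
\rho(x)=\frac{\sigma u_*T}{2\pi}(1+o(1))=\frac{N}{2\pi\sigma u_*}(1+o(1)).
\]
By Lemma \ref{l:E}, this is (\ref{main}) in the present case. The same lemma shows that (\ref{main}) implies (\ref{main2}). $\square$

\medskip

\textit{Proof of Theorem \ref{t:vec}.} Take $I=\{1,\dots,n\}$. By (\ref{KR}),
\[
\E_x\{g\}=\langle|\mathsf Z_I|\,g\rangle_1\big/\langle|\mathsf Z_I|\rangle_1 .
\]
Let $\mathsf A_I,\mathsf A_I'$ be the total masses of the two discrete measures in (\ref{prof}). Up to a shift by $1/n$, the profiles $\mathfrak m,\mathfrak m'$ are these measures divided by their masses. Since $|v|=|v'|=1$, we have $n^2\mathsf A_I\mathsf A_I'=e^{-2X_1}$, and therefore
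\[
\mathcal O=Z_I^{-2}=Nu_*^2\,\mathsf A_I\mathsf A_I'/\mathsf Z_I^2 .
\]
Almost surely $\mathsf A,\mathsf A'>0$ and $\mathsf Z\ne0$. The theorem now follows from the joint convergence and the $L_2$ bound in Lemma \ref{l:win}. $\square$

\end{document}
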